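\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbt}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dv}{div}

\title[Transverse instability of interacting shocks]
{Violent transverse instability of interacting shocks and the vanishing viscosity limit for the two-dimensional compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In one space dimension, entropy solutions of isentropic gas dynamics with small total variation are Lipschitz stable, however many shock interactions they contain. In several dimensions, each weak shock is stable and is a limit of Navier-Stokes flows. We show that these two stability theories have no common extension. For every $\gamma>1$ we construct planar entropy solutions of arbitrarily small total variation, without shear and with only weak Lax shocks, that amplify a linear perturbation of transverse wave number $k$ by a factor $\exp(k^{1/1000})$. In particular, there is a planar solution of small total variation around which the two-dimensional Euler equations are linearly ill-posed, on every time interval and with any finite loss of derivatives. We then prove that the amplification persists for the Navier-Stokes equations as the physical viscosity vanishes. Hence no Lipschitz stability estimate, even from $C^n$ to $L^1$, can hold uniformly in the viscosity over this class of planar flows. The instability is caused by interactions within one characteristic family. The rarefaction waves that they emit are arranged to form an acoustic duct and to drive it at parametric resonance.
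\end{abstract}

\keywords{Vanishing viscosity limit, compressible Navier-Stokes equations, interacting shocks, BV solutions, transverse instability, parametric resonance.}
\subjclass[2020]{76N10, 35Q31, 35Q30, 35L67, 35B35}

\maketitle
\tableofcontents

\section{Introduction}

Viscosity is expected to single out the physical solutions of the compressible Euler equations. In one dimension this expectation has been confirmed for flows with arbitrary patterns of weak shocks, by stability estimates that depend on the flow only through its total variation. In several dimensions the entropy condition does not give uniqueness, even for planar data \cite{CDK}, so a selection principle is needed all the more. It is then natural to ask whether planar flows with interacting shocks remain stable, uniformly in the viscosity, under perturbations that are not planar.

We study this question for the isentropic Navier-Stokes equations
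\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho\bu)=0,\qquad\qquad (x,y)\in\bbr\times\bbt,\quad \bbt=\bbr/2\pi\mathbb Z,\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p(\rho)=\eps\big(\nu\Delta\bu+(1-\nu)\nabla\dv\bu\big).
\end{cases}
\end{equation}
Here $\rho>0$ is the density, $\bu=(u,v)$ is the velocity, $p=\rho^\gamma/\gamma$ with $\gamma>1$, and $\nu\in(0,1]$ is fixed. The sound speed is $c=\rho^{(\gamma-1)/2}$. For $\eps=0$ we obtain the Euler equations
\begin{equation}\label{ES}
\rho_t+\dv(\rho\bu)=0,\qquad (\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p(\rho)=0 .
\end{equation}
We write $U=(\rho,\rho u,\rho v)$ and call a solution \emph{planar} if it is independent of $y$ and $v\equiv0$. In the mass coordinate, planar solutions are those of the viscous or inviscid $p$-system.

The planar theory is well developed. Solutions of small total variation exist globally \cite{Glimm} and depend Lipschitz continuously on their data in $L^1$ \cite{Bressan}. Bianchini and Bressan \cite{BB} proved this estimate uniformly for artificial viscosity, and Chen, Kang and Vasseur \cite{CKV} obtained these solutions as limits of Navier-Stokes flows with density-dependent viscosity. For constant physical viscosity, Hoff and Liu \cite{HL} treated one shock. Wang \cite{W} treated piecewise smooth flows with disjoint shocks, by the method of Goodman and Xin \cite{GX}. Collisions of two shocks were treated by Huang, Wang, Wang and Yang \cite{HWWY} for different families. Li, Wang and Wang \cite{LWW} treated the same family, where the collision emits a rarefaction wave. That paper is our starting point.

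In several dimensions, weak shocks are uniformly stable in the sense of Majda \cite{Majda}, and Francheteau and M\'etivier \cite{FM} obtained an existence time independent of the shock strength. Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} justified the vanishing viscosity limit to a curved shock under an Evans function condition. Recently, Chen, Cheng, Vasseur and Wang \cite{CCVW} proved that a weak planar shock is selected among inviscid limits of two-dimensional weak solutions with density-dependent viscosity. They compare the solution with a planar viscous flow by a Gronwall estimate, and so require the non-planar part of the data to be exponentially small in a negative power of $\eps$. In \cite{CCVW2} they point to shock interactions and general small BV data as a further goal.

On the negative side, Rauch \cite{Rauch} used a theorem of Brenner \cite{Brenner} to show that BV estimates fail in several dimensions. That obstruction is already present at a constant state, where it costs only finitely many derivatives. It leaves open whether planar BV flows are stable under smooth perturbations. We prove that they are not.

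\subsection{Shock interactions and the linearized Euler equations}

Put $\kappa_1=\frac{\gamma+1}4$ and $\kappa_2=\frac{3-\gamma}4$. The Riemann invariants and the characteristic speeds are
\[
w=u+\frac{2(c-1)}{\gamma-1},\qquad z=u-\frac{2(c-1)}{\gamma-1},
\]
\[
\lambda_1=u-c=-1+\kappa_2w+\kappa_1z,\qquad \lambda_2=u+c=1+\kappa_1w+\kappa_2z .
\]
Smooth planar solutions satisfy $w_t+\lambda_2w_x=0$ and $z_t+\lambda_1z_x=0$. A weak $1$-shock is determined by its left state and its strength $\bar\delta=z_--z_+>0$. Its right state and its speed $\sigma$ satisfy
\begin{equation}\label{hugoniot}
w_+-w_-=-\bar\delta^{\,3}\,\Psi(\rho_-,\bar\delta),\qquad
\sigma=\Sigma(w_-,z_-,\bar\delta)=\lambda_1^++\tfrac12\kappa_1\bar\delta+O(\bar\delta^2),
\end{equation}
where $\Psi$ and $\Sigma$ are smooth up to $\bar\delta=0$; see \cite{Smoller}. Expanding $[u]=-\sqrt{-[p][1/\rho]}$ gives
\[
\Psi_0:=\Psi(1,0)=(\gamma+1)^2/768>0 .
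\]
Because of this sign, a $1$-shock that absorbs a $1$-compression wave emits a $2$-rarefaction wave. This is the continuous version of the interaction in \cite{LWW}.

Let $\bar U$ be a planar solution that is smooth up to finitely many disjoint weak $1$-shocks $x=x_j(t)$. Perturb $(\rho,u,w,z,x_j)$ by $(\dot\rho,\dot u,W,Z,f_j)\cos ky$ and $v$ by $V\sin ky$. The perturbation of $U$ is
\[
\bq=(q_1\cos ky,\ q_2\cos ky,\ q_3\sin ky),\qquad q=(\dot\rho,\ u\dot\rho+\rho\dot u,\ \rho V).
\]
Linearizing \eqref{ES} and the Rankine-Hugoniot conditions gives
\begin{equation}\label{LE}
\begin{cases}
q_t+(Aq)_x+kBq=0 &\text{off the shocks},\\
[(A-\sigma_j)q]=(f_j[\bar U])'-kf_j[p]\,e_3 &\text{on } x=x_j(t),
\end{cases}
\end{equation}
where $\sigma_j=x_j'$, $e_3=(0,0,1)$ and
\[
Aq=\big(q_2,\ (c^2-u^2)q_1+2uq_2,\ uq_3\big),\qquad Bq=\big(q_3,\ uq_3,\ -c^2q_1\big).
\]
This is the linearized problem of \cite{Majda} at wave number $k$. For $k=0$ it is the equation for the generalized tangent vectors of \cite{BM}. We always take $f_j(0)=0$, and $q(0)\in C_c^\infty$ vanishing near the shocks. Then \eqref{LE} has a unique piecewise smooth solution; see Section \ref{sec:char}.

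\subsection{Main results}

\begin{theorem}\label{thm1}
Let $\gamma>1$. For each $k$ in an unbounded set of positive integers, there is a planar entropy solution $\bar U_k$ of \eqref{ES} on $[0,1]\times\bbr$ with the following properties.
\begin{enumerate}
\item It is smooth up to finitely many disjoint Lax $1$-shocks, it is constant for $x\le-3$ and for $x\ge3$, and
\[
\|\bar U_k(t)-(1,0,0)\|_{L^\infty}+\TV\bar U_k(t)\le k^{-1/6},\qquad 0\le t\le1 .
\]
\item Problem \eqref{LE} around $\bar U_k$, with wave number $k$, has a solution $q_k$ such that, for every $n$ and all $k\ge k_0(n)$,
\begin{equation}\label{growth}
\|\bq_k(0)\|_{C^n(\bbr\times\bbt)}\le \exp\big(-k^{1/1000}\big),\qquad \|\dot\rho_k(1)\|_{L^1(\bbr)}=1 .
\end{equation}
\end{enumerate}
\end{theorem}

The instability can be placed in a single solution, at arbitrarily small times.

\begin{theorem}\label{thm2}
For every $\delta_0>0$ there is a planar datum $U_0$, constant for $x<0$ and for $x>1$, with
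\[
\|U_0-(1,0,0)\|_{L^\infty}+\TV U_0\le\delta_0,
\]
whose entropy solution $\bar U$ has the following property. There are times $t_n\to0$, integers $k_n\to\infty$ and intervals $\mathcal I_n$ such that $\bar U$ is piecewise smooth in $[0,t_n]\times\mathcal I_n$, with finitely many disjoint Lax $1$-shocks. Moreover, \eqref{LE} with $k=k_n$ has a solution on $[0,t_n]$, supported in $\mathcal I_n$, with
\[
\|\bq(0)\|_{C^n(\bbr\times\bbt)}\le\exp\big(-k_n^{1/1000}\big),\qquad \|\dot\rho(t_n)\|_{L^1(\bbr)}=1 .
\]
\end{theorem}

We turn to \eqref{NS}. Let $\bar U$ be one of the solutions in Theorem \ref{thm1}. Let $Q_j(t,\xi)$ be the viscous shock profile, for $\eps=1$, that joins the traces of $\bar U$ at $x_j(t)$, normalized by $u=\frac12(u_-+u_+)$ at $\xi=0$. We say that planar solutions $U^\eps$ of \eqref{NS}, with $U_x^\eps\in C([0,1];H^\infty)$, \emph{resolve} $\bar U$ if the following hold.
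\begin{itemize}
\item[(R1)] The values of $U^\eps$ lie in a fixed compact subset of $\{\rho>0\}$, and $U^\eps\to\bar U$ locally uniformly off the shocks.
\item[(R2)] There are curves $X_j^\eps\to x_j$ in $C^1([0,1])$ such that
\[
\lim_{d\to0}\ \limsup_{\eps\to0}\ \sup_{|x-X_j^\eps(t)|\le d}
\Big|U^\eps(t,x)-Q_j\Big(t,\frac{x-X^\eps_j(t)}\eps\Big)\Big|=0 .
\]
\end{itemize}

Such families exist. For a piecewise smooth solution of the $p$-system with finitely many disjoint weak Lax shocks, Wang \cite{W}, following \cite{GX}, constructs viscous solutions whose difference from the matched asymptotic expansion tends to zero uniformly. This gives (R1) and (R2) in the mass coordinate. They carry over to Eulerian coordinates, because a point with Lagrangian speed $s$ has Eulerian speed $u+s/\rho$, which is constant across a profile of Lagrangian speed $s$. We use \cite{W} for nothing else.

\begin{theorem}\label{thm3}
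Let $\bar U_k$ and $\bq_k$ be as in Theorem \ref{thm1}, with $k\ge k_0(n)$, and let $U^\eps$ be any family that resolves $\bar U_k$. For all sufficiently small $\eps$ there is $s_0(\eps)>0$ such that, for $0<s<s_0(\eps)$, the solution $U^{\eps,s}$ of \eqref{NS} with initial data $U^\eps(0)+s\bq_k(0)$ is smooth on $[0,1]$ and satisfies
\[
\sup_{0\le t\le1}\|(U^{\eps,s}-U^\eps)(t)\|_{L^1((-3,3)\times\bbt)}
\ \ge\ \exp\big(k^{1/1000}\big)\,\|(U^{\eps,s}-U^\eps)(0)\|_{C^n(\bbr\times\bbt)} .
\]
\end{theorem}

\begin{remark}
The flows $\bar U_k$ have no shear, no contact discontinuity and no entropy gradient, and each of their shocks is uniformly stable. The instability is therefore not of Kelvin-Helmholtz or Rayleigh-Taylor type, and it is not an instability of a shock front. The theorems also hold in three dimensions, with perturbations independent of the third variable. The exponent $1/1000$ has not been optimized.
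\end{remark}

\begin{remark}
By Theorem \ref{thm3}, a Lipschitz comparison between two-dimensional and planar viscous flows, such as the one in \cite{CCVW}, cannot hold with a constant that is independent of $\eps$ and controlled by the total variation of the limit. This remains so if any finite number of derivatives is given up. Thus the uniform $L^1$ estimate that underlies \cite{BB} has no counterpart for \eqref{NS}, even when one of the two solutions is planar.
\end{remark}

\begin{remark}
We do not prove that the vanishing viscosity limit itself fails for some planar BV datum. The instability is established for linear perturbations, and for nonlinear ones of sufficiently small amplitude. Whether it can produce a second, non-planar limit is left open.
\end{remark}

\subsection{Main difficulties and the key ideas of the proof}

Three facts work against an instability.
\begin{itemize}
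\item {\bf Small total variation.} A sound wave that crosses the background waves transversally is changed only by their total strength, which is small.
\item {\bf Decay of rarefactions.} A sound wave that travels with the background waves feels them for longer. But a rarefaction present in the data has gradient $O(1/t)$ at time $t$, so the background cannot oscillate rapidly on its own.
\item {\bf One sign of emission.} Strengthening a $1$-shock does create sharp new $2$-waves, but by \eqref{hugoniot} they are always rarefactions.
\end{itemize}
We deal with them as follows.
\begin{itemize}
\item {\bf Reduction to a Klein-Gordon equation.} Consider a $2$-wave of amplitude and width about $\eta$, whose characteristics $x(t,\alpha)$ have $x_\alpha=\eta J$. A perturbation with $k^2\eta=2$ obeys $\phi_{t\alpha}=J\phi$ to leading order. This is the diffraction scaling of \cite{ZK,Hunter}. The reduced equation does not contain $\eta$, so a given amplification costs very little total variation.
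\item {\bf A convex potential with a growing mode.} In a simple wave, $J$ is affine in $t$. By sending many weak $1$-shocks through the wave, each absorbing a compression wave as it crosses, we can approximate a prescribed positive $J$ that is convex in $t$. We choose a harmonic well in $t+\alpha$ plus a small periodic function of $t-\alpha$. The well traps the wave and provides the convexity. The periodic term drives a parametric resonance. The use of such resonances to produce a loss of derivatives goes back to Colombini, De Giorgi and Spagnolo \cite{CDS}.
\item {\bf A sharp weight.} The reduction has polynomially small errors, while the growth is exponential. We therefore design the periodic term so that the energy inequality is almost an equality on the growing mode.
\item {\bf Concentration in the shock layers.} Linearized Navier-Stokes solutions that are bounded in $L^1$ may concentrate on the shocks. Explicit test functions show that they can do so only through translations of the viscous profiles. No stability estimate for the viscous problem is needed.
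\end{itemize}

Section \ref{sec2} constructs the growing mode of the reduced equation. Section \ref{sec3} builds the planar entropy solution and states two propositions on the linearized problems. The theorems are deduced in Section \ref{sec4}, and the two propositions are proved in Sections \ref{sec5} and \ref{sec6}.

{\bf Notation.} A jump $[\,\cdot\,]$ is the right trace minus the left trace. The construction depends on one large integer $L$. The constants in $C$, $O(\cdot)$ and $\lesssim$ are independent of $L$, except in Section \ref{sec6}, where $L$ is fixed.

\section{Approximate Wave Profile}\label{sec2}

Set
\begin{equation}\label{par1}
\Lambda=L^{-2},\qquad \mu=L^{-7},\qquad T=L^8 .
\end{equation}

\subsection{A resonant oscillator}

\begin{lemma}\label{lem:osc}
There are smooth functions $\omega,r,\vartheta$ of $\tau\in\bbr$, with
\[
|\omega-1|+|\vartheta'-1|\lesssim\mu,\qquad |\omega^{(n)}|\le C_n\mu L^n\quad(n\ge1),
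\]
such that $a=\omega^{-1}r\cos\vartheta$ satisfies $a'=-r\sin\vartheta$ and $a''+\omega^2a=0$. Define the nondecreasing function $G$ by
\begin{equation}\label{G}
(\log G)'=\frac{\max\{(\omega^2)',0\}}{2(\omega^2-\Lambda)},\qquad G(0)=1 .
\end{equation}
Then, for $|\tau|\le2T$,
\begin{equation}\label{sharp}
r(\tau)=\big(1+O(L^{-1})\big)G(\tau),\qquad \log G(\tau)=\mu\tau/\pi+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $b\ge0$ be smooth and $\pi$-periodic, supported within $1/L$ of $\pi\mathbb Z$, with integral $1$ over a period and $|b^{(n)}|\le C_nL^{n+1}$. Put $\tilde b=b(\cdot-\pi/2)$ and $P(\vartheta)=\int_0^\vartheta(b-\tilde b)$. Both $P$ and $P'\sin\vartheta\cos\vartheta$ are $O(1)$. Define
\[
\vartheta'=\frac{e^{\mu P(\vartheta)}}{1+\mu P'(\vartheta)\sin\vartheta\cos\vartheta},\qquad
\omega=e^{\mu P(\vartheta)},\qquad
\frac{r'}r=\frac{\omega'}\omega\cos^2\vartheta,
\]
with $\vartheta(0)=0$ and $r(0)=1$. The bounds on $\omega$ and $\vartheta'$ follow from the chain rule. The first equation can be written $\vartheta'=\omega-\frac{\omega'}\omega\sin\vartheta\cos\vartheta$. Differentiation then gives $a'=-r\sin\vartheta$ and $a''=-\omega^2a$.

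On the support of $b$ we have $\cos^2\vartheta=1+O(L^{-2})$, and on that of $\tilde b$ we have $\cos^2\vartheta=O(L^{-2})$. These supports are disjoint. Hence
\[
(\log r)'=\mu\vartheta'\big(b+O(L^{-2})(b+\tilde b)\big),\qquad
(\log G)'=\mu\vartheta'\,b\,\big(1+O(L^{-2})\big).
\]
Integrating and using $\mu T=L$, we obtain \eqref{sharp}.
\end{proof}

\subsection{The growing mode}

Define
\begin{equation}\label{J}
J(t,\alpha)=\Lambda^2(t+\alpha)^2+\omega(t-\alpha)^2-\Lambda,\qquad
\phi^*(t,\alpha)=a(t-\alpha)\,e^{-\Lambda(t+\alpha)^2/2}.
\end{equation}
With $\zeta=t+\alpha$ and $\tau=t-\alpha$ we have $\partial_t\partial_\alpha=\partial_\zeta^2-\partial_\tau^2$. Therefore
\begin{equation}\label{mode}
\phi^*_{t\alpha}=J\phi^*,\qquad
\psi^*:=\phi^*_\alpha=\big(r\sin\vartheta-\Lambda\zeta a\big)e^{-\Lambda\zeta^2/2}.
\end{equation}
Also $J_{tt}=2L^{-4}+O(L^{-5})$. Thus, for $0\le t\le T$, $|\alpha|\le2T$ and large $L$,
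\begin{equation}\label{Jbounds}
\tfrac12\le J\le T^2,\qquad |J_t|\le T,\qquad 0\le J_{tt}\le1,\qquad |J_{ttt}|\le1 .
\end{equation}

\subsection{A weighted estimate for the reduced equation}

On $D=[0,T]\times[-T,T]$ put
\[
\|\psi\|=\sup_D\frac{|\psi(t,\alpha)|}{G(t-\alpha)},\qquad
I\psi(t,\alpha)=-\int_\alpha^T\psi(t,\alpha')\,d\alpha' .
\]
The weight does not increase when $t$ decreases or $\alpha$ increases. In particular $\|I\psi\|\le2T\|\psi\|$. By \eqref{sharp} and \eqref{mode}, $\|\psi^*\|\lesssim1$.

\begin{lemma}\label{lem:model}
If $\psi$ and $R$ are bounded and measurable on $D$, and $\psi=R+\int_0^tJ\,I\psi\,ds$, then $\|\psi\|\lesssim T^{10}\|R\|$.
\end{lemma}

\begin{proof}
Consider first the equation $\psi_t=J\,I\psi$, which is a linear ODE in $L^2(-T,T)$. Then $\phi=I\psi$ solves $\phi_{t\alpha}=J\phi$ and vanishes at $\alpha=T$. With $g=G(t-\alpha)^{-2}$,
\begin{align*}
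\partial_t\big(g(\phi_\alpha^2+J\phi^2)\big)-\partial_\alpha\big(g(\phi_t^2+J\phi^2)\big)
=g'(\phi_\alpha^2+\phi_t^2)+2\big(g'J+g(\omega^2)'\big)\phi^2 .
\end{align*}
The right side is nonpositive, by \eqref{G} and $J\ge\omega^2-\Lambda$. After integration in $\alpha$, the boundary term vanishes at $\alpha=T$ and has a favorable sign at $\alpha=-T$. Hence the norm
\[
|\psi|_t=\Big(\int_{-T}^Tg\,\big(\psi^2+J(I\psi)^2\big)\,d\alpha\Big)^{1/2}
\]
does not increase along solutions. Note that $|\psi(t)|_t\lesssim T^{5/2}\|\psi\|$ for every $\psi$.

In the general case, $\tilde\psi=\psi-R$ solves $\tilde\psi_t=JI\tilde\psi+JIR$ with zero initial data, and $\|JIR\|\lesssim T^3\|R\|$. Duhamel's formula gives $|\tilde\psi(t)|_t\lesssim T^{13/2}\|R\|$. By the Cauchy-Schwarz inequality and the monotonicity of $G$, we get $\|I\tilde\psi\|\lesssim T^7\|R\|$. Integrating the equation for $\tilde\psi$ in time now gives $\|\tilde\psi\|\lesssim T^{10}\|R\|$.
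\end{proof}

\section{The Planar Solution and Uniform Estimates}\label{sec3}

The remaining parameters are
\begin{equation}\label{par2}
h=T^{-17},\quad N=T/h,\quad \delta=T^{-40},\quad \eta=2\delta^6,\quad k=\delta^{-3},\quad \theta=\eta T^3 .
\end{equation}
There will be $N$ shocks of strength about $\delta$. They reach the $2$-wave at the times $\hat t_j=(j-\frac12)h$ and cross it in time $O(\theta)$. Note that $k^2\eta=2$ and $N\delta=T^{-22}$.

Fix a cutoff $\chi(\alpha)=\chi_0(\alpha/T)$, where $\chi_0\in C_c^\infty(-2,2)$, $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. The function $\tilde J=1+\chi(J-1)$ also satisfies \eqref{Jbounds}.

\subsection{Construction of the interacting shocks}

\begin{proposition}\label{prop:planar}
For large $L$ there is a planar entropy solution $\bar U$ on $[0,T]\times\bbr$, smooth up to $N$ disjoint $1$-shocks with strengths in $[\delta,2\delta]$, such that
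\[
\|\bar U(t)-(1,0,0)\|_{L^\infty}+\TV\bar U(t)\lesssim N\delta .
\]
All its waves lie in $-2T<x<\frac52T$. It has $2$-characteristics $x(t,\alpha)$, $|\alpha|\le T$, with $x(0,\alpha)=\eta\int_0^\alpha J(0,\alpha')\,d\alpha'$, and the following hold in the region $(t,\alpha)\in D$.
\begin{enumerate}
\item The function $m=x_\alpha$ satisfies $|m/\eta-J|\lesssim T^2h$, and $m_+/m_-=1+O(\delta)$ at each shock.
\item $|w_x|\lesssim T$ and $|z_x|\lesssim\delta^{-3}$ off the shocks.
\item The $j$-th shock is present only for $t\in[\hat t_j,\hat t_j+C\theta]$. Outside these $N$ time intervals, $z_x=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use labels $|\alpha|\le2T$. Start with the $2$-simple wave
\[
z=0,\qquad x(0,\alpha)=\eta\int_0^\alpha\tilde J(0,\alpha')\,d\alpha',\qquad
w^0(\alpha)=\frac\eta{\kappa_1}\int_{-2T}^\alpha\tilde J_t(0,\alpha')\,d\alpha',
\]
extended by constant states on both sides. In any $2$-simple wave,
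\begin{equation}\label{simple}
(m/\eta)_t=K:=\kappa_1w_\alpha/\eta .
\end{equation}
Suppose that at time $(j-1)h$ we have a $2$-simple wave $w^{j-1}(\alpha)$, with constant invariant $z_*$, such that $K^{j-1}$ is supported in the support of $\chi$ and
\begin{equation}\label{induction}
\tfrac13\le m/\eta\le2T^2,\qquad |K^{j-1}|\le2T,\qquad |w^{j-1}|+|z_*|\le3j\delta .
\end{equation}
Continue it along straight characteristics for a time $h$. This changes $m/\eta$ by $O(Th)$. We now insert the $j$-th shock.

\smallskip
\noindent\textbf{Step 1: The shock.}
Prescribe its strength at the point where it meets the characteristic $\alpha$ by
\begin{equation}\label{strength}
\delta_j(\alpha)^3=\delta^3+\frac{\eta h}{\kappa_1\Psi_0}\int_\alpha^{2T}\tilde J_{tt}(\hat t_j,\alpha')\,d\alpha' .
\end{equation}
Then $\delta\le\delta_j\le2\delta$ and $0\le-\delta_j'\lesssim\eta h\delta^{-2}$. The left state and the strength determine, by \eqref{hugoniot}, the speed $\sigma$ and the right state
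\[
w^j=w^{j-1}-\delta_j^3\,\Psi(\rho_-,\delta_j),\qquad z^j=z_*-\delta_j .
\]
The shock meets the characteristic $\alpha$ at the time $\bar t(\alpha)$ defined by
\[
\bar t\,'=\frac{m_-}{\sigma-\lambda_2^-},\qquad \bar t(2T)=\hat t_j .
\]
Thus $\eta\lesssim-\bar t\,'\lesssim\eta T^2$, and the crossing lasts $O(\theta)$. Before and after the crossing, continue the shock as a straight line between constant states.

The same kinematic relation holds on the right side of the shock. Hence
\[
\frac{m_+}{m_-}=\frac{\sigma-\lambda_2^+}{\sigma-\lambda_2^-}=1+O(\delta).
\]
Differentiating $w^j$ and using \eqref{strength}, we find
\begin{equation}\label{Kstep}
K^j=K^{j-1}+h\tilde J_{tt}(\hat t_j,\alpha)+O(hN\delta+\delta^3T).
\end{equation}

\smallskip
\noindent\textbf{Step 2: The flow to the right of the shock.}
Give the label $\beta$ to the $1$-characteristic that reaches the shock from the right at time $\bar t(\beta)$. On the triangle $\Delta=\{-2T\le\beta\le\alpha\le2T\}$ set $w=w^j(\alpha)$ and $z=z^j(\beta)$. We seek $\mathsf t(\alpha,\beta)$ and $\mathsf x(\alpha,\beta)$ with
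\[
\mathsf x_\alpha=\lambda_1\mathsf t_\alpha,\qquad \mathsf x_\beta=\lambda_2\mathsf t_\beta,
\]
that parametrize the shock on the diagonal. This is the linear Cauchy problem
\begin{equation}\label{hodo}
2c\,\mathsf t_{\alpha\beta}=\kappa_1\big(z'\,\mathsf t_\alpha-w'\,\mathsf t_\beta\big),\qquad
(\mathsf t,\mathsf t_\alpha,\mathsf t_\beta)\big|_{\alpha=\beta}
=\Big(\bar t,\ \frac{\lambda_2^+-\sigma}{2c_+}\,\bar t\,',\ \frac{\sigma-\lambda_1^+}{2c_+}\,\bar t\,'\Big),
\end{equation}
which has a smooth solution on $\Delta$.

On the diagonal, $-\mathsf t_\alpha\gtrsim\eta$ and $-\mathsf t_\beta\gtrsim\delta\eta$, and both are $O(\eta T^2)$. Moreover $\int(|w'|+|z'|)\lesssim\delta^4$. Integrating \eqref{hodo} in $\beta$ and in $\alpha$, we first get $|\mathsf t_\alpha|+|\mathsf t_\beta|\lesssim\eta T^2$ on $\Delta$, and then
\[
|\mathsf t_\alpha(\alpha,\beta)-\mathsf t_\alpha(\alpha,\alpha)|
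+|\mathsf t_\beta(\alpha,\beta)-\mathsf t_\beta(\beta,\beta)|\lesssim\delta^4\eta T^2\le\delta^3\eta .
\]
So the lower bounds hold on all of $\Delta$, and $(\mathsf t,\mathsf x)$ is a local diffeomorphism.

It is also injective. Join two points of $\Delta$ by a horizontal and a vertical segment in $\Delta$. The images of the endpoints differ by $s_1(1,\bar\lambda_1)+s_2(1,\bar\lambda_2)$ with $\bar\lambda_1<0<\bar\lambda_2$, and $s_1=s_2=0$ only if the points coincide.

We thus have a smooth solution on the image of $\Delta$. There $\hat t_j\le t\le\hat t_j+C\theta$ and
\begin{equation}\label{intriangle}
m=-2c\,\mathsf t_\alpha=(1+O(\delta))\,m_-,\qquad z_x=\frac{z'}{2c\,\mathsf t_\beta}=O(\delta^{-3}).
\end{equation}
Near the side $\beta=-2T$ this solution is a $2$-simple wave, and we continue it forward in time up to $jh$. Near the side $\alpha=2T$ it is a $1$-simple wave. Since $\tilde J_{tt}\ge0$, we have $z'\ge0$ and so $z_x\le0$. The $1$-wave is therefore compressive, and its characteristics spread backward in time. It extends smoothly to $t=0$, and it stays to the right of the shock because $\lambda_1^+<\sigma$.

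\smallskip
\noindent\textbf{Step 3: Conclusion.}
By \eqref{Kstep}, \eqref{Jbounds} and \eqref{par2}, the difference $K^j-\tilde J_t(jh,\cdot)$ changes by $O(h^2)$ at each step. Hence it is $O(Th)$. By \eqref{simple} and \eqref{intriangle}, $m/\eta$ increases during one step by
\[
hK^{j-1}+O(h^2+\delta T^2+\theta T)=\tilde J(jh,\cdot)-\tilde J((j-1)h,\cdot)+O(Th^2).
\]
Therefore $m/\eta-\tilde J=O(T^2h)$ at all times. This closes the induction \eqref{induction} and gives (1). It also gives the bound on $w_x=\eta K/(\kappa_1m)$, which together with \eqref{intriangle} proves (2). Statement (3) holds by construction.

All $1$-waves have speed $-1+O(N\delta)$, and the $2$-wave has speed $1+O(N\delta)$. So the $j$-th shock and its compression wave stay within $O(N\delta T)=o(h)$ of the line $x+t=2\hat t_j$. These lines are $2h$ apart, so the pieces for different $j$ do not meet. Outside the $2$-wave they are separated by constant states, which match by construction. The total variation is $O(N\delta+\eta T^2)=O(N\delta)$.
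\end{proof}

\subsection{The linearized Euler equations}

Consider \eqref{LE} around this solution, with $k$ as in \eqref{par2} and the irrotational initial data
\begin{equation}\label{data}
W=2\partial_x\phi_0,\qquad Z=0,\qquad V=-k\phi_0,\qquad f_j=0,
\end{equation}
where $\phi_0(x(0,\alpha))=\chi(2\alpha)\phi^*(0,\alpha)$. These data are supported in $|\alpha|<T$, away from the shocks.

\begin{proposition}\label{prop:growth}
For large $L$, the solution of \eqref{LE}, \eqref{data} satisfies
\[
\big\|\tfrac12mW-\psi^*\big\|+\|mZ\|\lesssim T^{-3}.
\]
\end{proposition}

The proof is given in Section \ref{sec5}.

\subsection{The linearized Navier-Stokes equations}

Let $U^\eps$ be a planar solution of \eqref{NS}, and let $A^\eps,B^\eps$ be the matrices $A,B$ evaluated at $U^\eps$. The linearization of \eqref{NS} at wave number $k$ is
\begin{equation}\label{LNS}
q_t+(A^\eps q)_x+kB^\eps q=\eps
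\begin{pmatrix}
0\\
\dot u_{xx}+(1-\nu)kV_x-\nu k^2\dot u\\
\nu V_{xx}-(1-\nu)k\dot u_x-k^2V
\end{pmatrix},
\end{equation}
where $\dot u=(q_2-u^\eps q_1)/\rho^\eps$ and $V=q_3/\rho^\eps$.

\begin{proposition}\label{prop:viscous}
Fix $L$ and a wave number $k$. Let $\bar U$ be the solution of Proposition \ref{prop:planar}, with $(t,x)$ divided by $T$, and let $U^\eps$ resolve $\bar U$. Let $q$ and $q^\eps$ solve \eqref{LE} and \eqref{LNS} with the same data $q_0\in C_c^\infty(-1,1)$, vanishing near the shocks. Then
\[
\liminf_{\eps\to0}\ \sup_{0\le t\le1}\|q^\eps(t)\|_{L^1(-3,3)}\ \ge\ \|q(1)\|_{L^1(-3/2,\,3/2)} .
\]
\end{proposition}

The proof is given in Section \ref{sec6}.

\section{Proof of the Main Theorems}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm1}]
We have $\dot\rho=\rho(W-Z)/(2c)$ and $dx=m\,d\alpha$. At time $T$ and for $-T\le\alpha\le-T+\pi$, the variable $\zeta$ lies in $[0,\pi]$ and $\tau$ lies in $[2T-\pi,2T]$. Proposition \ref{prop:growth}, \eqref{mode} and \eqref{sharp} give
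\[
\|\dot\rho(T)\|_{L^1}\gtrsim\int_{2T-\pi}^{2T}G(\tau)\big(|\sin\vartheta(\tau)|-CL^{-1}\big)\,d\tau\gtrsim e^{2L/\pi}.
\]
At $t=0$ we have $\partial_x=(\eta J)^{-1}\partial_\alpha$, and
\[
r(-\alpha)e^{-\Lambda\alpha^2/2}\lesssim e^{\mu|\alpha|-\Lambda\alpha^2/2}\lesssim1 .
\]
By Lemma \ref{lem:osc}, each derivative of the data \eqref{data} and of the background on their support is therefore bounded by a power of $L$.

Divide $(t,x,y)$ by $T$. The time interval becomes $[0,1]$, and the wave number becomes the integer $k=T^{121}=L^{968}$. The oscillation and total variation are $O(T^{-22})$, which is less than $k^{-1/6}$ for large $L$. After normalizing the perturbation by $\|\dot\rho(1)\|_{L^1}=1$, we have
\begin{equation}\label{final}
\|\bq(0)\|_{C^n}\le L^{C_n}e^{-2L/\pi}.
\end{equation}
Since $k^{1/1000}=L^{0.968}$, this proves \eqref{growth}. By finite speed of propagation, the perturbation is supported in $|x|<3/2$.
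\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Besides dilations and translations, \eqref{ES} has the symmetries
\[
(\rho,u,v)\mapsto(\rho_0\rho,\ u_0+c_0u,\ c_0v),\qquad (x,y)\mapsto(u_0t+c_0x,\ c_0y),\qquad c_0=\rho_0^{(\gamma-1)/2},
\]
which act transitively on planar states. For $n\ge1$, take the solution of Theorem \ref{thm1} with $L=L_n$. Apply a symmetry so that its right end state equals the left end state of the previous copy, or $(1,0,0)$ if $n=1$. Dilate it by a factor $t_n\in[2^{-n}/200,\,2^{-n}/100]$, chosen so that the new wave number $k_n$ is an integer. Center it at $x=2^{-n}$.

The copies define an initial datum $U_0$. If $L_n\to\infty$ fast enough, all the symmetries are close to the identity and $U_0$ satisfies the required smallness bound. Let $\mathcal I_n$ be the interval of radius $4t_n$ about $2^{-n}$. No wave from another copy reaches $\mathcal I_n$ before time $t_n$. By uniqueness and finite speed of propagation \cite{Bressan}, the entropy solution coincides with the $n$-th copy in $[0,t_n]\times\mathcal I_n$.

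Finally, $k_n\lesssim2^nL_n^{968}$, and the dilation changes \eqref{final} by a factor depending only on $n$. The stated bound follows by taking $L_n$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For fixed $\eps$, the solution $U^\eps$ is smooth and stays away from vacuum. By the local $H^n$ theory for \eqref{NS} (see \cite{MN}), $U^{\eps,s}$ exists on $[0,1]$ for small $s$. As $s\to0$, the quotient $(U^{\eps,s}-U^\eps)/s$ converges in $C([0,1];L^2)$ to $\bq^\eps$, where $q^\eps$ solves \eqref{LNS} with data $q_k(0)$.

Use the $\ell^1$ norm on vectors. Since $\int_\bbt|\cos ky|\,dy=\int_\bbt|\sin ky|\,dy=4$, Proposition \ref{prop:viscous} gives
\[
\liminf_{\eps\to0}\ \sup_{0\le t\le1}\|\bq^\eps(t)\|_{L^1((-3,3)\times\bbt)}\ge4 .
\]
So for small $\eps$, and then small $s$, the left side of the inequality in Theorem \ref{thm3} is at least $s$. By \eqref{growth}, the right side is at most $s$.
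\end{proof}

\section{Proof of the Estimates in Proposition \ref{prop:growth}}\label{sec5}

\subsection{Characteristic form}\label{sec:char}

Off the shocks, \eqref{LE} is equivalent to
\begin{align}
W_t+\lambda_2W_x&=-w_x(\kappa_1W+\kappa_2Z)-kcV,\label{eqW}\\
Z_t+\lambda_1Z_x&=-z_x(\kappa_2W+\kappa_1Z)+kcV,\label{eqZ}\\
V_t+uV_x&=\tfrac12kc\,(W-Z).\label{eqV}
\end{align}
At a shock, the variations of the traces are $W^\sharp=W+fw_x$ and $Z^\sharp=Z+fz_x$. The first two jump conditions in \eqref{LE} are the linearization of the planar Rankine-Hugoniot conditions in these variables.

The planar Rankine-Hugoniot conditions have a nonzero Jacobian with respect to $(w_+,\sigma)$. Indeed, $\lambda_2^+\ne\sigma$, and $[\bar U]$ is not parallel to the eigenvector $r_2^+$ of $A_+$ belonging to $\lambda_2^+$. We may therefore linearize \eqref{hugoniot} instead. This expresses $[W^\sharp]$ and $f'$ linearly in $W_-^\sharp$ and $Z_\pm^\sharp$, with
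\begin{equation}\label{jumps}
\delta^{-2}\big|[W^\sharp]\big|+|f'|\lesssim|W_-^\sharp|+|Z_-^\sharp|+|Z_+^\sharp| .
\end{equation}
Since $[p]=-\rho(u-\sigma)[u]$, the third jump condition is
\begin{equation}\label{jumpV}
[V]=kf[u].
\end{equation}
Only the characteristics carrying $W_+$ and $V_+$ leave the shock. These two quantities and $f'$ are determined by $f$ and the incoming ones. So the problem is uniquely solvable by the method of characteristics, and the solution is piecewise smooth.

For the data \eqref{data}, the perturbation vanishes to the right of the $2$-characteristic $\alpha=T$. In particular, $f_j=0$ until the $j$-th shock enters $D$.

\subsection{Lower order estimates}

On $D$ put
\[
\psi=\tfrac12mW,\qquad \phi=-V/k .
\]
Let $\|f\|$ be the supremum of $|f_j|/G$ over the parts of the shocks in $D$. All these norms are finite, and $\|W\|\lesssim\eta^{-1}\|\psi\|$.

Follow a $1$-characteristic, a particle path or a shock backward in time from a point of $D$. Along it $-d\alpha/dt$ is comparable to $1/m$. So it reaches $\alpha=T$ or $t=0$ within a time $O(\theta)$, and the weight $G(t-\alpha)$ does not increase along the way. A backward $1$-characteristic meets no shock, by the Lax inequalities. A particle path meets at most one shock in $D$.

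Integrating \eqref{eqZ} and the equation for $f$, we get
\begin{align}
\|Z\|&\lesssim\theta\big(\delta^{-3}\eta^{-1}\|\psi\|+\delta^{-3}\|Z\|+k^2\|\phi\|\big),\label{Zest}\\
\|f\|&\lesssim\theta\big(\eta^{-1}\|\psi\|+\|Z\|+\delta^{-3}\|f\|\big).\label{fest}
\end{align}
Along a particle path $d\alpha/dt=-c/m$, so \eqref{eqV} and \eqref{jumpV} become
\[
\frac{d\phi}{d\alpha}=\psi-\tfrac12mZ,\qquad [\phi]=-f[u].
\]
Let $s(\alpha')\in[t-C\theta,t]$ be the time at which the backward particle path from $(t,\alpha)$ meets the characteristic $\alpha'$. Put $s(\alpha')=0$ if it reaches the initial line first. Since $\phi=I\psi$ at $t=0$,
\begin{equation}\label{phirep}
\phi(t,\alpha)=-\int_\alpha^T\psi(s(\alpha'),\alpha')\,d\alpha'+O\big(\theta\|Z\|+\delta\|f\|\big)\,G(t-\alpha).
\end{equation}
In particular $\|\phi\|\lesssim T\|\psi\|+\theta\|Z\|+\delta\|f\|$. We combine this with \eqref{Zest} and \eqref{fest}, and use \eqref{par2} to absorb the small terms. The result is
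\begin{equation}\label{lower}
\|\phi\|\lesssim T\|\psi\|,\qquad \|f\|\lesssim T^3\|\psi\|,\qquad \|Z\|\lesssim T^3\delta^{-3}\|\psi\| .
\end{equation}

\subsection{Comparison with the reduced equation}

Along a $2$-characteristic, $m_t=(\kappa_1w_x+\kappa_2z_x)m$. By \eqref{eqW} and $k^2\eta=2$, the derivative of $\psi$ at fixed $\alpha$ is
\begin{equation}\label{psit}
\psi_t=\frac{cm}\eta\,\phi+\kappa_2z_x\psi-\tfrac12\kappa_2\,mw_xZ .
\end{equation}
At a shock, \eqref{jumps}, \eqref{lower} and Proposition \ref{prop:planar} give
\begin{equation}\label{psijump}
\frac{|[\psi]|}G\lesssim\delta\|\psi\|+\eta T^2\big(\delta^2\|Z\|+\delta^{-1}\|f\|\big)\lesssim\delta\|\psi\| .
\end{equation}
The right side of \eqref{psit} is $O(\delta^{-3})\|\psi\|G$, and $\theta\delta^{-3}\le\delta$. So on any time interval of length $C\theta$, the function $\psi(\cdot,\alpha)$ changes by $O(\delta)\|\psi\|G$. We may therefore replace $s(\alpha')$ by $t$ in \eqref{phirep}, which gives
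\begin{equation}\label{phiI}
\|\phi-I\psi\|\lesssim\delta T^3\|\psi\| .
\end{equation}

Now integrate \eqref{psit} in time, including the jumps, and write
\[
\psi(t,\alpha)=\psi(0,\alpha)+\int_0^tJ\,I\psi\,ds+R(t,\alpha).
\]
Since $c=1+O(N\delta)$, we have $|cm/\eta-J|\lesssim T^2h$. The contributions to $\|R\|/\|\psi\|$ are as follows.
\begin{itemize}
\item Replacing $cm/\eta$ by $J$ gives $O(T^4h)$, by \eqref{lower}.
\item Replacing $\phi$ by $I\psi$ gives $O(T^6\delta)$, by \eqref{phiI}.
\item The $N$ jumps \eqref{psijump}, and the term $\kappa_2z_x\psi$, which vanishes outside $N$ intervals of length $C\theta$, give $O(N\delta)$.
\item The last term of \eqref{psit} gives $O(\eta T^7\delta^{-3})$.
\end{itemize}
Hence $\|R\|\lesssim T^{-13}\|\psi\|$.

By \eqref{mode},
\[
\psi^*(t,\alpha)=\psi^*(0,\alpha)+\int_0^tJ\,I\psi^*\,ds+\int_0^tJ(s,\alpha)\,\phi^*(s,T)\,ds .
\]
The last term and the difference $\psi(0,\cdot)-\psi^*(0,\cdot)$ involve $\phi^*$ and $\psi^*$ only where $|\zeta|\ge T/2$. Their weighted norms are $O(e^{-\Lambda T^2/10})$, and $\Lambda T^2=L^{14}$. Lemma \ref{lem:model}, applied to $\psi-\psi^*$, gives
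\[
\|\psi-\psi^*\|\lesssim T^{-3}\big(\|\psi\|+1\big)\lesssim T^{-3}\big(\|\psi-\psi^*\|+1\big).
\]
Thus $\|\psi-\psi^*\|\lesssim T^{-3}$ for large $L$. Finally, \eqref{lower} gives $\|mZ\|\lesssim\eta T^5\delta^{-3}\le T^{-3}$. \qed

\section{Proof of the Vanishing Viscosity Limit in Proposition \ref{prop:viscous}}\label{sec6}

We may assume that the lower limit is finite, and pass to a sequence $\eps\to0$ that attains it. By \eqref{LNS}, the functions $q^\eps$ are equicontinuous in time with values in $\mathcal D'(-3,3)$. Along a subsequence, $q^\eps(t)$ converges weakly as a measure on $(-3,3)$ for every $t\in[0,1]$. We may also assume that $|q^\eps|$, $\dot u^\eps$, $A^\eps q^\eps$ and $B^\eps q^\eps$ converge weakly as measures in $(t,x)$.

Let $\tilde q$ be the restriction of the limit of $q^\eps$ to the complement of the shocks. By (R1), the limits of $A^\eps q^\eps$ and $B^\eps q^\eps$ off the shocks are $A\tilde q$ and $B\tilde q$. We must identify the parts carried by the shocks.

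\subsection{Concentration in the shock layers}

\begin{lemma}\label{lem:conc}
There are $\tilde f_j\in L^\infty(0,1)$ such that the parts of the limits of $q^\eps$, $A^\eps q^\eps$ and $B^\eps q^\eps$ carried by the $j$-th shock are, respectively,
\[
-\tilde f_j[\bar U],\qquad -\tilde f_j\,\sigma_j[\bar U],\qquad \tilde f_j[p]\,e_3,
\]
times the Dirac mass at $x=x_j(t)$.
\end{lemma}

\begin{proof}
We drop the index $j$. Put $\xi=(x-X^\eps(t))/\eps$ and $\chi_d=\chi_0((x-X^\eps(t))/d)$. Call a sequence $F^\eps$ \emph{negligible} if
\[
\lim_{d\to0}\ \limsup_{\eps\to0}\Big|\iint g(t)\,\chi_d\,F^\eps\,dx\,dt\Big|=0
\qquad\text{for all } g\in C_c^\infty(0,1).
\]
If a negligible sequence converges weakly, its limit has no part on the shock. By (R2) and the $L^1$ bound, replacing $U^\eps$ by $Q(t,\xi)$, or $(X^\eps)'$ by $\sigma$, in a coefficient of $q^\eps$ produces a negligible error.

In the rest of the proof, $\rho,u,c$ denote the values on the profile $Q$. The mass flux $M=\rho(u-\sigma)$ is positive and independent of $\xi$. Its variation is $\dot M=(u-\sigma)\dot\rho+\rho\dot u$. The quantities $\dot M,\dot u,V$ are linear coordinates for $q$, and
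\[
(A-\sigma)q=\big(\dot M,\ \ u\dot M+M\dot u+c^2\dot\rho,\ \ MV\big).
\]

\smallskip
\noindent\textbf{Step 1: Test functions.}
Let $\ell(t,\xi)$ be bounded together with $\ell_t$ and $\ell_\xi$. Test each equation of \eqref{LNS} with
\[
\Theta=g(t)\,\chi_d\ \eps\int_0^{\xi}\ell(t,\xi')\,d\xi' .
\]
Both $\Theta$ and $\Theta_t+(X^\eps)'\Theta_x$ are $O(d)$, while
\[
\Theta_x=g\chi_d\,\ell+O\big(\mathbf 1_{\{d\le|x-X^\eps|\le2d\}}\big),\qquad
\eps\Theta_{xx}=g\chi_d\,\ell_\xi+O(\eps/d).
\]
The limit of $|q^\eps|$ is a finite measure, so its mass on $\{d\le|x-x_j(t)|\le2d\}$ tends to zero with $d$. It follows that the three sequences
\begin{equation}\label{negl}
\ell\dot M^\eps,\qquad
\ell\big(u\dot M^\eps+M\dot u^\eps+c^2\dot\rho^\eps\big)+\ell_\xi\dot u^\eps,\qquad
(M\ell+\nu\ell_\xi)V^\eps
\end{equation}
are negligible.

\smallskip
\noindent\textbf{Step 2: Choice of $\ell$.}
Let $\Gamma(t,\xi)$ be bounded together with its first derivatives. By \eqref{negl}, $\Gamma\dot M^\eps$ is negligible. So is $\Gamma V^\eps$, because $M\ell+\nu\ell_\xi=\Gamma$ has a bounded solution with bounded derivatives.

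Eliminating $\dot\rho$ from the second expression in \eqref{negl}, we see that
\[
(\ell_\xi+e\ell)\,\dot u^\eps\ \text{ is negligible},\qquad e=M\Big(1-\frac{c^2}{(u-\sigma)^2}\Big).
\]
The profile equation $u_\xi=Mu+p+\text{const}$ gives $u_{\xi\xi}=e\,u_\xi$. The Lax inequalities give $e(t,-\infty)>0>e(t,+\infty)$. If $\int\Gamma u_\xi\,d\xi=0$ for all $t$, then
\[
\ell(t,\xi)=\int_{-\infty}^\xi\Gamma(t,\xi')\exp\Big(-\int_{\xi'}^\xi e\Big)d\xi'
=-\int_\xi^{\infty}\Gamma(t,\xi')\exp\Big(\int^{\xi'}_\xi e\Big)d\xi'
\]
solves $\ell_\xi+e\ell=\Gamma$. The first formula for $\xi\le0$ and the second for $\xi\ge0$ have exponentially decaying kernels. So $\ell$, $\ell_t$ and $\ell_\xi$ are bounded, and $\Gamma\dot u^\eps$ is negligible.

\smallskip
\noindent\textbf{Step 3: Conclusion.}
Define $\tilde f$ by requiring that the part of the limit of $\dot u^\eps$ on the shock be $-\tilde f[u]$ times the Dirac mass. The $L^1$ bound gives $\tilde f\in L^\infty$.

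Let $\Phi(U)$ be a row of the identity matrix, of $A$, or of $B$. Write
\[
\Phi(Q)q=\Gamma_1\dot M+\Gamma_2\dot u+\Gamma_3V .
\]
By Step 2, $\Phi(U^\eps)q^\eps$ differs by a negligible sequence from $[u]^{-1}\big(\int\Gamma_2u_\xi\,d\xi\big)\dot u^\eps$. For $q=Q_\xi$ we have $\dot M=V=0$ and $\dot u=u_\xi$. So the part of the limit of $\Phi(U^\eps)q^\eps$ on the shock has density
\[
-\tilde f\int\Gamma_2u_\xi\,d\xi=-\tilde f\int\Phi(Q)Q_\xi\,d\xi .
\]
The integrals of $Q_\xi$, $A(Q)Q_\xi$ and $B(Q)Q_\xi$ are $[\bar U]$, $\sigma[\bar U]$ and $-[p]e_3$. This proves the lemma.
\end{proof}

\subsection{Identification of the limit}

Let $\Theta$ be a $C^1$ vector function with compact support in $[0,1]\times(-3,3)$. Passing to the limit in \eqref{LNS}, first for smooth $\Theta$, and using Lemma \ref{lem:conc}, we get
\begin{equation}\label{weak}
\begin{aligned}
\lim_{\eps\to0}\int q^\eps(1)\cdot\Theta(1)\,dx-\int q_0\cdot\Theta(0)\,dx
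&=\iint\big(\Theta_t+A^{\mathsf T}\Theta_x-kB^{\mathsf T}\Theta\big)\cdot d\tilde q\\
&\quad-\sum_j\int_0^1\tilde f_j\Big([\bar U]\cdot\frac{d\Theta}{dt}+k[p]\,\Theta_3\Big)dt .
\end{aligned}
\end{equation}
Here $d\Theta/dt$ is the derivative along the $j$-th shock. This is the formulation of \eqref{LE} for measures; compare \cite{GR}.

Identity \eqref{weak} remains true if $\Theta$ is continuous, and is $C^1$ up to each side of each shock. To see this, straighten the shocks and mollify in $x$. The tangential derivative converges uniformly, the normal derivative converges boundedly off the shocks, and $\tilde q$ has no mass on the shocks.

Let $\Theta^1\in C_c^\infty(-3/2,3/2)$ vanish near the points $x_j(1)$. We choose for $\Theta$ the continuous solution of the backward problem
\[
\Theta_t+A^{\mathsf T}\Theta_x-kB^{\mathsf T}\Theta=0\ \text{ off the shocks},\qquad
[\bar U]\cdot\frac{d\Theta}{dt}+k[p]\,\Theta_3=0\ \text{ on the shocks},
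\]
with $\Theta(1)=\Theta^1$.

This problem is solvable by characteristics. Backward in time, the components $r_2^+\cdot\Theta$ and $e_3\cdot\Theta$ arrive at a shock from the right. The condition on the shock is an ODE for $[\bar U]\cdot\Theta$. Since $r_2^+$, $e_3$ and $[\bar U]$ form a basis, these three quantities determine $\Theta$ on the shock. That value supplies the data for all characteristics that leave the shock backward in time. The solution is piecewise smooth, and it is supported in $|x|<3$ because all speeds are at most $1+o(1)$ in size.

For this $\Theta$, the right side of \eqref{weak} vanishes. The solution $(q,f_j)$ of \eqref{LE} satisfies the same identity. Therefore
\[
\lim_{\eps\to0}\int q^\eps(1)\cdot\Theta^1\,dx=\int q_0\cdot\Theta(0)\,dx=\int q(1)\cdot\Theta^1\,dx .
\]
Taking the supremum over all such $\Theta^1$ with components bounded by $1$ proves Proposition \ref{prop:viscous}. \qed

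\begin{thebibliography}{00}

\bibitem{BB} Bianchini, S., Bressan, A.: \textit{Vanishing viscosity solutions of nonlinear hyperbolic systems.} Ann. of Math. {\bf 161}, 223-342 (2005).

\bibitem{Brenner} Brenner, P.: \textit{The Cauchy problem for symmetric hyperbolic systems in $L_p$.} Math. Scand. {\bf 19}, 27-37 (1966).

\bibitem{Bressan} Bressan, A.: \textit{Hyperbolic systems of conservation laws. The one-dimensional Cauchy problem.} Oxford University Press, Oxford, 2000.

\bibitem{BM} Bressan, A., Marson, A.: \textit{A variational calculus for discontinuous solutions of systems of conservation laws.} Comm. Partial Differential Equations {\bf 20}, 1491-1552 (1995).

\bibitem{CCVW} Chen, G., Cheng, J., Vasseur, A. and Wang, Y.: \textit{Uniqueness and stability of planar shock wave to 2D compressible Euler equations in the vanishing viscosity limit of compressible Navier-Stokes equations.} arXiv:2610.10341 (2026).

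\bibitem{CCVW2} Chen, G., Cheng, J., Vasseur, A. and Wang, Y.: \textit{Relative entropy and the inviscid limit for planar shocks of the multi-D Burgers' equation.} arXiv:2610.19303 (2026).

\bibitem{CKV} Chen, G., Kang, M.-J. and Vasseur, A.: \textit{From Navier-Stokes to BV solutions of the barotropic Euler equations.} arXiv:2401.09305 (2024).

\bibitem{CDK} Chiodaroli, E., De Lellis, C. and Kreml, O.: \textit{Global ill-posedness of the isentropic system of gas dynamics.} Comm. Pure Appl. Math. {\bf 68}, 1157-1190 (2015).

\bibitem{CDS} Colombini, F., De Giorgi, E. and Spagnolo, S.: \textit{Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 6}, 511-559 (1979).

\bibitem{FM} Francheteau, J., M\'etivier, G.: \textit{Existence de chocs faibles pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels.} Ast\'erisque {\bf 268} (2000).

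\bibitem{Glimm} Glimm, J.: \textit{Solutions in the large for nonlinear hyperbolic systems of equations.} Comm. Pure Appl. Math. {\bf 18}, 697-715 (1965).

\bibitem{GR} Godlewski, E., Raviart, P.-A.: \textit{The linearized stability of solutions of nonlinear hyperbolic systems of conservation laws. A general numerical approach.} Math. Comput. Simulation {\bf 50}, 77-95 (1999).

\bibitem{GX} Goodman, J., Xin, Z.: \textit{Viscous limits for piecewise smooth solutions to systems of conservation laws.} Arch. Rational Mech. Anal. {\bf 121}, 235-265 (1992).

\bibitem{GMWZ} Gu\`es, O., M\'etivier, G., Williams, M. and Zumbrun, K.: \textit{Navier-Stokes regularization of multidimensional Euler shocks.} Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 39}, 75-175 (2006).

\bibitem{HL} Hoff, D., Liu, T.-P.: \textit{The inviscid limit for the Navier-Stokes equations of compressible, isentropic flow with shock data.} Indiana Univ. Math. J. {\bf 38}, 861-915 (1989).

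\bibitem{HWWY} Huang, F., Wang, Y., Wang, Y. and Yang, T.: \textit{Vanishing viscosity of isentropic Navier-Stokes equations for interacting shocks.} Sci. China Math. {\bf 58}, 653-672 (2015).

\bibitem{Hunter} Hunter, J. K.: \textit{Transverse diffraction of nonlinear waves and singular rays.} SIAM J. Appl. Math. {\bf 48}, 1-37 (1988).

\bibitem{LWW} Li, L.-A., Wang, D. and Wang, Y.: \textit{Vanishing viscosity limit to two interacting shocks from the same family for the compressible Navier-Stokes equations.} arXiv:2608.06173 (2026).

\bibitem{Majda} Majda, A.: \textit{The stability of multidimensional shock fronts.} Mem. Amer. Math. Soc. {\bf 41}, no. 275 (1983).

\bibitem{MN} Matsumura, A., Nishida, T.: \textit{The initial value problem for the equations of motion of viscous and heat-conductive gases.} J. Math. Kyoto Univ. {\bf 20}, 67-104 (1980).

\bibitem{Rauch} Rauch, J.: \textit{BV estimates fail for most quasilinear hyperbolic systems in dimensions greater than one.} Comm. Math. Phys. {\bf 106}, 481-484 (1986).

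\bibitem{Smoller} Smoller, J.: \textit{Shock waves and reaction-diffusion equations.} Second edition, Springer-Verlag, New York, 1994.

\bibitem{W} Wang, H.: \textit{Viscous limits for piecewise smooth solutions of the $p$-system.} J. Math. Anal. Appl. {\bf 299}, 411-432 (2004).

\bibitem{ZK} Zabolotskaya, E. A., Khokhlov, R. V.: \textit{Quasi-plane waves in the nonlinear acoustics of confined beams.} Sov. Phys. Acoust. {\bf 15}, 35-40 (1969).

\end{thebibliography}
\end{document}
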